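# Bounded flip-width is bounded merge-width, and polynomial expansion gives polynomial colouring numbers

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a graph class has bounded flip-width if and only if it has bounded merge-width, and if and only if all its weakly sparse transductions have bounded expansion. This confirms conjectures of Toruńczyk and of Dreier and Toruńczyk. The witnessing merge sequences can be found in polynomial time. By the same method we prove that $\mathrm{scol}_r(G)=O(r^2\nabla_r(G)^2)$ for every graph with an edge. Hence classes of polynomial expansion have polynomial strong colouring numbers, which answers a question of Joret and Wood.

## 1. Introduction

Hickingbotham [H] proved that $\mathrm{copwidth}_r(G)\le \mathrm{scol}_{4r}(G)$: a good vertex order gives a winning strategy in a pursuit game. Dreier and Toruńczyk [DT] proved a dense counterpart: bounded merge-width implies bounded flip-width. We prove the converse in the dense setting, and a polynomial converse in the sparse setting.

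### Definitions

Graphs are finite, simple and non-empty. We write $V=V(G)$ and $n=|V|$. Logarithms are to base 2.

A *depth-$r$ minor* is a minor whose branch sets have radius at most $r$. Let $\nabla_r(G)$ be the maximum of $|E(H)|/|V(H)|$ over depth-$r$ minors $H$ of $G$. Let $\omega_r(G)\le 2\nabla_r(G)+1$ be the largest order of a complete depth-$r$ minor. A class has *bounded expansion* if $\nabla_r$ is bounded on it by a function of $r$, and *polynomial expansion* if this function can be taken polynomial. It is *weakly sparse* if it excludes some $K_{t,t}$ as a subgraph.

In a vertex order, $v$ *strongly $r$-reaches* $u\preceq v$ if some $v$–$u$ path of length at most $r$ has all its internal vertices after $v$. The number $\mathrm{scol}_r(G)$ is the least $k$ such that, in some order, every vertex strongly $r$-reaches at most $k$ vertices.

Let $\mathcal P$ be a partition of $V$. A *$\mathcal P$-flip* of $G$ is given by a symmetric map $h:\mathcal P\times\mathcal P\to\{0,1\}$. It complements the adjacency of distinct $u\in\alpha$, $v\in\beta$ whenever $h(\alpha,\beta)=1$. *Flip-width* [T] is defined by a pursuit game played with flips. We use it only through facts (F1) and (F2) below.

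A *merge sequence* [DT] is a sequence $(\mathcal R_0,R_0),\dots,(\mathcal R_m,R_m)$ such that:

- the $\mathcal R_i$ are successively coarser partitions of $V$, from the singletons to $\{V\}$;
- $R_0\subseteq\dots\subseteq R_m\subseteq\binom V2$;
- for any $A,B\in\mathcal R_i$, possibly equal, the pairs between $A$ and $B$ outside $R_i$ are all edges or all non-edges.

Its *radius-$r$ width* is the maximum, over $i<m$, of the number of parts of $\mathcal R_i$ met by a radius-$r$ ball of the graph $(V,R_{i+1})$. A class has *bounded merge-width* if, for every $r$, its graphs have merge sequences of bounded radius-$r$ width.

Formulas are first-order and may use adjacency and unary predicates, called colours. A class $\mathcal D$ is a *transduction* of $\mathcal C$ if there is a formula $\varphi(x,y)$ such that every graph of $\mathcal D$ arises as follows: colour some $G\in\mathcal C$, join distinct $u,v$ when $\varphi(u,v)\vee\varphi(v,u)$ holds, and take an induced subgraph.

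A class has *linear neighbourhood complexity* if, for some $c$, its graphs satisfy $|\{N(v)\cap A:v\in V\}|\le c|A|$ for all non-empty $A\subseteq V$.

### The dense theorem

**Theorem 1.** *The following are equivalent for every graph class $\mathcal C$.*

- **(a)** *$\mathcal C$ has bounded merge-width.*
- **(b)** *$\mathcal C$ has bounded flip-width.*
- **(c)** *Every weakly sparse transduction of $\mathcal C$ has bounded expansion.*
- **(d)** *Every transduction of $\mathcal C$ has linear neighbourhood complexity.*
- **(e)** *For all formulas $\varphi_1,\varphi_2$ there is a constant $c$ with the following property. If, in a coloured graph from $\mathcal C$, they define equivalence relations on a set $B$ with $n_1$ and $n_2$ classes, then $\varphi_1\wedge\varphi_2$ has at most $c(n_1+n_2)$ classes on $B$.*

The implications (a)⇒(b)⇒(c) are known:

- **(F1)** Bounded merge-width implies bounded flip-width [DT].
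- **(F2)** Bounded flip-width is preserved by transductions, and weakly sparse classes of bounded flip-width have bounded expansion [T].

The converses were conjectured in [T, DT]. Bonamy and Geniet [BG] proved that classes of bounded merge-width have linear neighbourhood complexity and are χ-bounded. By Theorem 1, both conclusions hold for bounded flip-width.

The best previous bounds for classes satisfying (b) or (c) come from recent theorems on the wider family of monadically dependent classes. They give neighbourhood complexity $|A|^{1+o(1)}$ [DMMPT] and radius-$r$ merge-width $n^{o(1)}$ [DMPT].

Our proof also solves the problem of computing constant-width decompositions for classes of bounded merge-width, recorded as open in [DMT].

**Theorem 2.** *There is a deterministic algorithm that, given $G$ and $r$, outputs a merge sequence of $G$ in time polynomial in $n+r$. For every $r$ and every class of bounded flip-width, the radius-$r$ width of the output is bounded on that class.*

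### The sparse theorem

Zhu [Z] characterised bounded expansion by strong colouring numbers. The best previous bound in terms of $r$ and $\nabla_r$ was $\mathrm{scol}_r\le(r+\nabla_r)^{O(r)}$ [D, GKRSS]. Joret and Wood asked whether polynomial expansion implies polynomial strong colouring numbers; see [ER] and [BCEJM, Question 1]. The analogue for weak colouring numbers is false [GKRSS].

**Theorem 3.** *For every graph $G$ with an edge and every $r\ge1$,*
$$\mathrm{scol}_r(G)\le 10^4\,r^2\,\nabla_r(G)\,\omega_r(G).$$
*Moreover, $G$ has a single order in which, for every $r$, each vertex strongly $r$-reaches $O(r^6\nabla_r(G)\omega_r(G))$ vertices.*

The resulting exponent 2 of $\nabla_r$ is optimal (Section 5). Orders that work for all radii were known with bounds exponential in $r$ [HK].

**Corollary 4.** *Every graph satisfies $\mathrm{scol}_r\le10^4r^2(\mathrm{copwidth}_{2r+1})^2$. For every class, polynomial expansion, polynomial strong colouring numbers and polynomial cop-width are equivalent.*

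### Method and credit

Section 3 lowers the dimension of a set system by definable partitions, in the spirit of [DEMMPT, DMMPT]. The new point is an extremal choice of the ground set, which makes every loss a constant.

Section 4 follows the architecture of [DMPT]: a chain of parameter sets, types over them, and one flip per level. There the levels are built one after another, and each adds to the width. Here all levels grow *simultaneously*, by rules whose cost stays bounded however the other levels change. The same device proves Theorem 3.

Lemma 11 is a form of the metric conversion in [B+, DDGNPT]. The sampling in Lemma 12 is in the tradition of the crossing lemma and [BLR].

## 2. Nested levels

Given sets $Y_0,Y_1,\dots\subseteq V$, all but finitely many empty, put
$$X_0=V,\qquad X_{i+1}=Y_i\cup Y_{i+1}\cup Y_{i+2}\cup\cdots.\tag{1}$$
Thus $X_0\supseteq X_1\supseteq\cdots$.

**Lemma 5.** *If $|Y_i|\le|X_i|/4$ for all $i$, then $|X_{i+1}|\le|X_i|/2$ for all $i$. In particular, $X_i=\emptyset$ for $i>\log n$.*

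*Proof.* The claim holds for large $i$. Since $X_{i+1}=Y_i\cup X_{i+2}$, downward induction gives $|X_{i+1}|\le|X_i|/4+|X_{i+1}|/2$. ∎

Both constructions below start with all $Y_i$ empty and only add vertices to them. At every moment, the sets $X_i$ are defined by (1).

## 3. Linearly many types

**Lemma 6.** *Each of (c) and (d) implies (e).*

*Proof.* Choose transversals $Z_1,Z_2,B_0\subseteq B$ of the classes of $\varphi_1$, $\varphi_2$ and $\varphi_1\wedge\varphi_2$. Put $Z=Z_1\cup Z_2$. Form a bipartite graph $\Gamma$ by joining each $b\in B_0\setminus Z$ to its representatives in $Z_1$ and $Z_2$. These graphs form a transduction of $\mathcal C$.

At most two vertices of $B_0\setminus Z$ have any given neighbourhood. So it suffices to show that $O(|Z|)$ neighbourhoods occur. Under (d) this is immediate.

Under (c), the graphs $\Gamma$ are $K_{3,3}$-free, so $\nabla_1(\Gamma)$ is bounded. The two-element neighbourhoods are the edges of a depth-1 minor on $Z$. Hence at most $(\nabla_1(\Gamma)+1)|Z|$ neighbourhoods occur. ∎

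For a formula $\varphi(x,y)$, the *trace* of a vertex $b$ on $A$ is $\{a\in A:\varphi(b,a)\}$. A set family *shatters* $T$ if every subset of $T$ is the intersection of $T$ with a member. Its *VC-dimension* is the largest size of a shattered set. We use one standard fact:

- **(F3)** In a finite family $\mathcal F$ of distinct sets with VC-dimension at most $d$, at most $d|\mathcal F|$ unordered pairs of members differ in exactly one element [HLW].

**Lemma 7.** *Assume (e). For every $\varphi(x,y)$ there is a constant $c$ such that, in every coloured graph from $\mathcal C$, each non-empty set $A$ has at most $c|A|$ traces. In particular, (e) implies (d).*

*Proof.* Write $E_A$ for the relation of having the same trace on $A$. It is defined by a fixed formula using a colour for $A$.

First we bound the VC-dimension. Suppose the traces shatter the disjoint union of two $m$-sets $A_1,A_2$. Choose $m^2$ vertices realising all traces with one element in each set. On these vertices, $E_{A_1}$ and $E_{A_2}$ have $m$ classes each, and their conjunction has $m^2$. By (e), $m$ is bounded. So the VC-dimension is at most a constant $d\ge1$.

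In a given coloured graph, choose a non-empty set $A$ maximising
$$\Lambda=\frac{\text{number of traces on }A}{|A|}.$$
Suppose that $\Lambda$ can be arbitrarily large, and consider graphs in which it is. Below, implicit constants and defining formulas depend only on $\mathcal C$ and $\varphi$, and we may add colours.

For $k=0,\dots,d$ we construct $A_k\subseteq A$, a set $B_k\subseteq V$, and a definable equivalence relation $F_k$ on $B_k$ such that:

1. $|B_k|=\Omega(\Lambda|A|)$;
2. $F_k$ has $O(|A|)$ classes;
3. within each class, the traces on $A_k$ are distinct and have VC-dimension at most $d-k$.

For $k=d$, property 3 makes every class a singleton. Properties 1 and 2 then give $\Lambda=O(1)$, a contradiction.

Start with $A_0=A$, a transversal $B_0$ of $E_A$, and a single class. Now let $k<d$.

*Choosing $A_{k+1}$.* For $A'\subseteq A_k$, let $\nu(A')$ be the number of classes of $F_k\wedge E_{A'}$ on $B_k$. By (e) and the maximality of $\Lambda$,
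$$\nu(A')=O(|A|+\Lambda|A'|).\tag{2}$$
Put $\lambda=|B_k|/(2|A|)=\Omega(\Lambda)$. Choose $A_{k+1}\subseteq A_k$ maximising $\nu(A')-\lambda|A'|$.

Since $\nu(A_k)=|B_k|$, comparison with $A_k$ gives $\nu(A_{k+1})\ge|B_k|/2=\Omega(\Lambda|A|)$. For large $\Lambda$, (2) therefore forces $|A_{k+1}|=\Omega(|A|)$. The choice of $A_{k+1}$ also gives
$$\nu(A_{k+1})-\nu(A_{k+1}\setminus\{a\})\ge\lambda\qquad\text{for all }a\in A_{k+1}.\tag{3}$$

*Choosing $B_{k+1}$.* Let $B'\subseteq B_k$ be a transversal of $F_k\wedge E_{A_{k+1}}$. Join two vertices of $B'$ by an edge labelled $a$ if they are $F_k$-equivalent and their traces on $A_{k+1}$ differ exactly in $a$.

The left side of (3) counts the edges labelled $a$. So there are $\Omega(\Lambda|A|)$ edges. By (F3), applied within each class, the number of edges is at most $d$ times the number of non-isolated vertices. Hence there are $\Omega(\Lambda|A|)$ non-isolated vertices, and at least half of them have degree at most $4d$.

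The edges at a vertex have distinct labels. Take a uniformly random subset $L\subseteq A_{k+1}$. A vertex of degree between 1 and $4d$ has exactly one incident label in $L$ with probability at least $2^{-4d}$. So we can fix $L$ such that the set $B_{k+1}$ of vertices with exactly one incident label in $L$ satisfies property 1. Call this label $f(b)$. The function $f$ is definable using further colours for $B'$, $A_{k+1}$ and $L$.

*Choosing $F_{k+1}$.* Group the vertices $b\in B_{k+1}$ by $f(b)$ and the truth value of $\varphi(b,f(b))$. This is a definable equivalence relation with at most $2|A|$ classes. Let $F_{k+1}$ be its conjunction with $F_k$. Property 2 follows from (e).

Consider an $F_{k+1}$-class on which $f$ has value $a$. Its traces on $A_{k+1}$ are distinct, by the choice of $B'$. They all agree at $a$, so a set $T$ that they shatter avoids $a$. Toggling $a$ in any of them gives a trace from the same $F_k$-class. Hence that $F_k$-class shatters $T\cup\{a\}$, and $|T|\le d-k-1$. This proves property 3 and completes the construction.

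For (d), apply the result to the formula $x\ne y\wedge(\varphi(x,y)\vee\varphi(y,x))$. ∎

We now define partitions $\mathcal T_j(X)$ of $V$ for $X\subseteq V$. A vertex does not count as its own non-neighbour.

- In $\mathcal T_0(X)$, the vertices of $X$ are singletons, and the other vertices are grouped by their neighbourhood in $X$.
- Two vertices share a part of $\mathcal T_{j+1}(X)$ if they share a part of $\mathcal T_j(X)$, have neighbours in the same parts of $\mathcal T_j(X)$, and have non-neighbours in the same parts of $\mathcal T_j(X)$.

By induction on $j$, enlarging $X$ refines $\mathcal T_j(X)$.

**Lemma 8.** *Assume (e). For every $q$ there is $C\ge1$ such that every $G\in\mathcal C$ satisfies*
$$|\mathcal T_q(X)|\le C\max(1,|X|)\qquad\text{for all }X\subseteq V.\tag{4}$$

*Proof.* The equivalence relation $\equiv_j$ of $\mathcal T_j(X)$ is defined by a formula depending only on $j$, with a colour for $X$. The case $q=0$ follows from Lemma 7.

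Let $Z$ be a transversal of $\mathcal T_j(X)$. Apply Lemma 7 to the formulas "$x$ has a neighbour $\equiv_j y$" and "$x$ has a non-neighbour $\equiv_j y$". Equality of their traces on $Z$ gives two definable equivalence relations, each with $O(|Z|)$ classes. Their conjunction with $\equiv_j$ is $\equiv_{j+1}$. By two applications of (e), it has $O(|Z|)$ classes. ∎

## 4. From few types to merge sequences

Let $M$ be the adjacency matrix of $G$, with zero diagonal. When a partition $\mathcal Q$ is specified, $\|U\|$ denotes the number of its parts that meet $U$.

### Making approximate neighbourhoods symmetric

**Lemma 9.** *Let $\mathcal Q$ refine $\mathcal P$, and let $k\ge1$ be an integer. Suppose that for each $\alpha\in\mathcal P$ there is a union $U_\alpha$ of parts of $\mathcal P$ with $\|N(u)\triangle U_\alpha\|\le k$ for all $u\in\alpha$. Then some $\mathcal P$-flip $H$ has $\|N_H(u)\|\le3k^2$ for all $u$.*

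*Proof.* Put $g(\alpha,\beta)=1$ if $\beta\subseteq U_\alpha$, and $g(\alpha,\beta)=0$ otherwise. Call $\alpha$ *large* if $\|\alpha\|>2k$, and *small* otherwise.

For large $\alpha$, let $W_\alpha$ be the union of the parts $\beta$ with $g(\alpha,\beta)\ne g(\beta,\alpha)$. Choose $u_1,\dots,u_{2k+1}\in\alpha$ in distinct parts of $\mathcal Q$. If $v\in\beta\subseteq W_\alpha$, then $M(v,u_j)=g(\beta,\alpha)$ for at least $k+1$ indices $j$. For each of them, $v\in N(u_j)\triangle U_\alpha$. Double counting gives $(k+1)\|W_\alpha\|\le(2k+1)k$, so $\|W_\alpha\|\le2k$.

Fix a vertex $z_\alpha$ in each part $\alpha$, and define a symmetric $h$ as follows.

- If $\alpha$ and $\beta$ are small, use $M(z_\alpha,z_\beta)$.
- If $\alpha$ is small and $\beta$ is large, use $g(\alpha,\beta)$.
- If both are large, use either of $g(\alpha,\beta)$ and $g(\beta,\alpha)$.

Let $H$ be the resulting flip. For $u\in\alpha$,
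$$N_H(u)\subseteq(N(u)\triangle U_\alpha)\ \cup\ \bigcup\{\beta:h(\alpha,\beta)\ne g(\alpha,\beta)\}.$$
If $\alpha$ is large, the last union lies in $W_\alpha$. If $\alpha$ is small, it consists of small parts $\beta$ with $z_\beta\in N(z_\alpha)\triangle U_\alpha$, and there are at most $k$ of these. In both cases $\|N_H(u)\|\le k+2k^2\le 3k^2$. ∎

### The simultaneous construction

**Proposition 10.** *For every $C$ there is $D$ with the following property. If $G$ satisfies (4) for some $q$, then there are sets $V=X_0\supseteq\dots\supseteq X_m=\emptyset$ and, for each $i<m$, a $\mathcal T_0(X_{i+1})$-flip $H_i$ in which every neighbourhood meets at most $D$ parts of $\mathcal T_q(X_i)$.*

*Proof.* Choose an integer $K\ge C$ with
$$8C^2\bigl(1+\log(4CK)\bigr)\le\sqrt K/4.$$
We grow sets $S_i$ and $T_i$, initially empty. Put $Y_i=S_i\cup T_i$ and define $X_i$ by (1).

At level $i$, the notation $\|\cdot\|$ refers to the current partition $\mathcal Q_i=\mathcal T_q(X_i)$. This partition only becomes finer as the process runs. The *cells* of level $i$ are the classes of vertices having the same neighbourhood in $S_i$. Since $S_i\subseteq X_{i+1}\subseteq X_i$, each cell is a union of parts of $\mathcal T_0(X_{i+1})$, and hence of parts of $\mathcal Q_i$.

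Call level $i$ *active* if $|\mathcal Q_i|>K$. An active level stays active, and has $X_i\neq\emptyset$ by (4). Apply the following rules at active levels, in any order, for as long as possible.

1. If a vertex $v$ satisfies
$$\sum_{\text{cells }\beta}\min\bigl(\|\beta\cap N(v)\|,\ \|\beta\setminus N(v)\|\bigr)>K,$$
add $v$ to $S_i$.
2. If a cell contains no vertex of $T_i$, add one of its vertices to $T_i$.
3. If a cell $\beta$ has $\|\beta\|\ge4K$, and the set $\beta$ has not been tested at this level, *test* it as follows. Choose a set $W_\beta\subseteq\beta$ of $4K$ vertices in distinct parts of $\mathcal Q_i$. Add to $T_i$ at most $1+2\log(4CK)$ vertices that together meet every set $(N(u)\triangle N(v))\cap W_\beta$ of size at least $2K$.

A test is always possible. By (4) there are at most $(4CK)^2$ sets to meet, and each contains at least half of $W_\beta$. So a greedily chosen vertex meets at least half of those that remain.

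*Claim: at all times, $|Y_i|\le|X_i|/4$ for every $i$.*

At an inactive level $Y_i$ is empty, so let level $i$ be active. Consider the potential
$$\Phi=\sum_{\text{cells }\beta}\sqrt{\|\beta\|}\ \le\ |\mathcal Q_i|.$$
Refining $\mathcal Q_i$ does not decrease $\Phi$. The cells change only under Rule 1 at level $i$, which splits each $\beta$ into $\beta\cap N(v)$ and $\beta\setminus N(v)$. For $a,b\ge0$ we have
$$\sqrt a+\sqrt b-\sqrt{a+b}\ge\tfrac12\sqrt{\min(a,b)}.$$
Summing over cells and using $\sum\sqrt{x_\beta}\ge\sqrt{\sum x_\beta}$, we see that Rule 1 increases $\Phi$ by at least $\sqrt K/2$. Hence
$$\max(1,|S_i|)\le\sigma:=2|\mathcal Q_i|/\sqrt K.$$

By (4), there are at most $C\sigma$ cells. The vertices added by Rule 2 lie in distinct cells, so there are at most $C\sigma$ of them. Cells evolve by splitting, so at most $2C\sigma$ sets have ever been cells. This bounds the number of tests. Therefore
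$$|Y_i|\le\sigma+C\sigma+2C\sigma\bigl(1+2\log(4CK)\bigr)\le4C\sigma\bigl(1+\log(4CK)\bigr).$$
Since $\sigma\le2C|X_i|/\sqrt K$, the claim follows from the choice of $K$.

By Lemma 5, only levels $i\le\log n$ are ever active. Each of them sees $O(n)$ rule applications, so the process stops. We now work with the final sets.

At an inactive level, take $H_i=G$. Its neighbourhoods meet at most $K$ parts.

At an active level, Rule 1 no longer applies. So each vertex $u$ has a union of cells $\widetilde N(u)$ with $\|N(u)\triangle\widetilde N(u)\|\le K$. Let $u,v$ share a part of $\mathcal T_0(X_{i+1})$. Then they have the same neighbours in $T_i$. Put
$$F=(N(u)\triangle\widetilde N(u))\cup(N(v)\triangle\widetilde N(v)),\qquad\text{so that }\|F\|\le2K.$$

Consider a cell $\beta\subseteq\widetilde N(u)\triangle\widetilde N(v)$. Every vertex of $\beta\setminus F$ lies in $N(u)\triangle N(v)$. This has two consequences.

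- By Rule 2, $\beta$ contains a vertex of $T_i$, which must lie in $F$. So there are at most $2K$ such cells.
- We have $\|\beta\|<4K$. Otherwise $\beta$ was tested. The vertices of $W_\beta$ still lie in distinct parts, so at least $2K$ of them avoid $F$. The test then put a vertex of $N(u)\triangle N(v)$ into $T_i$, a contradiction.

Thus $\|N(u)\triangle\widetilde N(v)\|\le K+8K^2\le9K^2$. Apply Lemma 9 with $\mathcal P=\mathcal T_0(X_{i+1})$ and $\mathcal Q=\mathcal Q_i$, taking $U_\alpha=\widetilde N(v)$ for any fixed $v\in\alpha$. This gives $H_i$ with $D=243K^4$. ∎

### Assembling the merge sequence

Fix a linear order on $V$. For $X\subseteq V$, let $Z(X)$ consist of the least vertex of each part of $\mathcal T_0(X)$. Let $\mathcal R(X)$ be the refinement of $\mathcal T_1(X)$ by neighbourhoods in $Z(X)$. Enlarging $X$ enlarges $Z(X)$, and therefore refines $\mathcal R(X)$.

Let $\alpha,\beta\in\mathcal T_0(X)$, possibly equal. The pairs between them form two graphs: one of edges and one of non-edges. Call a pair of distinct vertices $u\in\alpha$, $v\in\beta$ *$X$-close* if their distance is at most 5 in both graphs. Every $\mathcal T_0(X)$-flip contains one of the two graphs. So an $X$-close pair has distance at most 5 in every such flip.

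**Lemma 11.** *Between any two parts of $\mathcal R(X)$, possibly equal, the pairs that are not $X$-close are all edges or all non-edges.*

*Proof.* Let $u,u'\in\alpha$ share a part of $\mathcal R(X)$, and likewise $v,v'\in\beta$. Suppose $uv$ is an edge and $u'v'$ is a non-edge.

For $e\in\{0,1\}$, an *$e$-walk* is a sequence alternating between $\alpha$ and $\beta$ whose consecutive pairs have $M$-value $e$. A 0-walk may repeat a vertex consecutively, which is harmless. It suffices to find a 1-walk from $u'$ to $v'$, or a 0-walk from $u$ to $v$, of length at most 5.

Let $a\in\alpha$ and $b\in\beta$ be the vertices of $Z(X)$. Then $M(u,b)=M(u',b)$ and $M(a,v)=M(a,v')$. If both values are 1, use $u',b,u,v,a,v'$. If both are 0, use $u,b,u',v',a,v$.

Otherwise, by symmetry, assume $M(u,b)=1$ and $M(a,v)=0$. By the definition of $\mathcal T_1(X)$, the vertex $v'$ has a neighbour $x\in\alpha$, and $u$ has a non-neighbour $y\in\beta$.

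- If $M(x,v)=1$, use the 1-walk $u',b,u,v,x,v'$.
- If $M(u',y)=0$, use the 0-walk $u,y,u',v',a,v$.
- Otherwise use $u',y,x,v'$ if $M(x,y)=1$, and $u,y,x,v$ if $M(x,y)=0$. ∎

**Proof of Theorem 1.** By (F1), (F2) and Lemmas 6 and 7, it remains to prove (e)⇒(a). Fix $r$, and apply Lemma 8 and Proposition 10 with $q=5r+1$.

Let $\mathcal R_i=\mathcal R(X_i)$. Let $R_i$ consist of the pairs that are $X_j$-close for some $j\le i$. Append $(\{V\},\binom V2)$ as a last term. By Lemma 11 this is a merge sequence. The last step has width at most $|\mathcal R(\emptyset)|\le8$.

Fix $i<m$ and write $\mathcal T_j=\mathcal T_j(X_i)$. For every $\ell\le i+1$, the graph $H_i$ is a $\mathcal T_0(X_\ell)$-flip. Hence every radius-$r$ ball of $(V,R_{i+1})$ lies in a radius-$5r$ ball of $H_i$.

Let $j<q$ and $U\in\mathcal T_{j+1}$. Since $H_i$ is a $\mathcal T_0$-flip, all vertices of $U$ have $H_i$-neighbours in the same parts of $\mathcal T_j$. There are at most $D$ such parts, because $\mathcal T_q$ refines $\mathcal T_j$. So $U$ and its $H_i$-neighbours together meet at most $D+1$ parts of $\mathcal T_j$.

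By induction on $s$, a radius-$s$ ball of $H_i$ meets at most $(D+1)^s$ parts of $\mathcal T_{q-s}$. In particular, a radius-$5r$ ball meets at most $(D+1)^{5r}$ parts of $\mathcal T_1$.

Finally, let $U\in\mathcal T_1$. Its vertices can disagree on the least vertex of $\beta\in\mathcal T_0$ only if $U\subseteq\beta$, or if they have both a neighbour and a non-neighbour in $\beta$. In the latter case they have an $H_i$-neighbour in $\beta$. So there are at most $D+1$ such parts $\beta$, and $U$ splits into at most $2^{D+1}$ parts of $\mathcal R_i$.

The radius-$r$ width is therefore at most $2^{D+1}(D+1)^{5r}$, which depends only on $\mathcal C$ and $r$. ∎

**Proof of Theorem 2.** Run the process of Proposition 10 with $q=5r+1$, for $K=1,2,\dots$. Perform the tests greedily, which does not require knowing $C$. Abandon a run as soon as some $|Y_i|>|X_i|/4$. By Lemma 5, a run has $O(n\log n)$ steps, and each step takes polynomial time.

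The run with $K=n$ succeeds, since no level is active. On a class of bounded flip-width, the run with the constant $K$ from Proposition 10 also succeeds. The analysis of the final sets used only that no rule applies. So the first successful run gives $D=243K^4$ with $K$ bounded on the class. The partitions $\mathcal R_i$ and the sets $R_i$ are computed directly from their definitions. ∎

## 5. Polynomial strong colouring numbers

Fix a graph $G$ with an edge, so that $\nabla_r\ge1/2$ and $\omega_r\ge2$. Paths are directed from a *tail* to a *head*. Write $P^\circ$ for the vertex set of $P$ without its head.

**Lemma 12.** *Let $\mathcal F$ be a set of paths of lengths between 1 and $r$ with both ends in $X$, no two having the same tail and the same head. Suppose each vertex lies in at most $c$ of the sets $P^\circ$. Then, for $0<p\le1/(4r)$,*
$$|\mathcal F|\le\bigl(16prc\,\nabla_r+2\omega_r/p\bigr)|X|.$$

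*Proof.* Say that $P$ and $Q$ *conflict* if their heads differ and $P^\circ\cap Q^\circ\ne\emptyset$. Each path conflicts with at most $rc$ others.

Put each vertex of $X$ into a set $A$ independently with probability $p$. Call $P$ *good* if:

- its head is in $A$;
- $P^\circ\cap A=\emptyset$;
- it conflicts with at most $4prc$ paths whose heads are in $A$.

Given the first condition, the second fails with probability at most $rp\le1/4$. The third fails with probability at most $1/4$, by Markov's inequality. So $P$ is good with probability at least $p/2$.

Fix $A$. A *link* is a pair of good paths with the same tail. Their heads are then distinct. Take a maximal family $\mathcal L$ of links with distinct pairs of heads, such that no path of one link conflicts with a path of another. Let $J$ be the graph on $A$ whose edges are these pairs of heads.

We claim that $J$ is a depth-$r$ minor of $G$. Start with branch sets $\{a\}$ for $a\in A$. For each link $\{P,Q\}\in\mathcal L$, add $P$ to the branch set of its head. Add to the branch set of the head of $Q$ the longest final segment of $Q$ that avoids $P^\circ$. The two sets are adjacent, since the tail of $Q$ is in $P^\circ$. All branch sets have radius at most $r$. They are disjoint, by goodness and the absence of conflicts between links. This proves the claim, so $|\mathcal L|\le\nabla_r|A|$.

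At most $8prc|\mathcal L|$ good paths conflict with a path of $\mathcal L$. Among the other good paths, any two with the same tail have heads adjacent in $J$, by the maximality of $\mathcal L$. So at most $\omega_r$ of them have any given tail.

The number of good paths is thus at most $8prc\nabla_r|A|+\omega_r|X|$. Taking expectations gives
$$p|\mathcal F|/2\le(8p^2rc\nabla_r+\omega_r)|X|.\qquad∎$$

**Proof of Theorem 3.** Take a finite set $I$ of radii and positive numbers $\varepsilon_r$ with $\sum_{r\in I}\varepsilon_r\le1/4$. Put
$$K_r=\lceil512\,r^2\nabla_r\omega_r/\varepsilon_r^2\rceil.$$
We find an order in which every vertex strongly $r$-reaches at most $K_r$ vertices, for all $r\in I$. The first statement then follows from $I=\{r\}$ and $\varepsilon_r=1/4$. The second follows from $I=\{1,\dots,n\}$ and $\varepsilon_r=1/(4r(r+1))$, since radii above $n$ add no paths.

For each $i\ge0$ and $r\in I$ we grow a set $\mathcal F_{i,r}$ of paths, initially empty. Let $Y_{i,r}$ consist of the vertices that are the tail of at least $K_r$ of these paths, or lie in $P^\circ$ for at least $rK_r$ of them. Put $Y_i=\bigcup_rY_{i,r}$ and define $X_i$ by (1). Apply the following rule for as long as possible.

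> Add to $\mathcal F_{i,r}$ a path $P$ of length between 1 and $r$, with both ends in $X_i$ and $P^\circ\cap X_{i+1}=\emptyset$, provided that no path of $\mathcal F_{i,r}$ has the same tail and head.

Since $Y_{i,r}\subseteq X_{i+1}$, no vertex ever lies in $P^\circ$ for more than $rK_r$ paths of $\mathcal F_{i,r}$. Since $X_i$ only grows, the ends of these paths stay in $X_i$. Counting incidences gives $|Y_{i,r}|\le2|\mathcal F_{i,r}|/K_r$.

Apply Lemma 12 with $c=rK_r$ and $p=\varepsilon_r/(64r^2\nabla_r)$. At all times,
$$|Y_{i,r}|\le\Bigl(32pr^2\nabla_r+\frac{4\omega_r}{pK_r}\Bigr)|X_i|\le\varepsilon_r|X_i|.$$
Thus $|Y_i|\le|X_i|/4$. By Lemma 5, only levels $i\le\log n$ receive paths. Each $\mathcal F_{i,r}$ has at most $n^2$ paths, so the process stops.

The *level* of $v$ is the index $i$ with $v\in X_i\setminus X_{i+1}$. Order the vertices by decreasing level, breaking ties arbitrarily.

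Suppose $v$ has level $i$ and strongly $r$-reaches $u\ne v$ along a path $P$. Then $u\in X_i$ and $P^\circ\cap X_{i+1}=\emptyset$. As the rule no longer applies, $\mathcal F_{i,r}$ contains a path from $v$ to $u$. Since $v\notin Y_{i,r}$, there are at most $K_r-1$ such vertices $u$. ∎

**Proof of Corollary 4.** In the radius-$s$ cop-width game, the cops announce their next positions. The robber then runs along a path of length at most $s$ that avoids the cops who stay in place. The least number of cops that can catch him is $\mathrm{copwidth}_s$.

Take a depth-$r$ minor of minimum degree $\delta$. Against at most $\delta$ cops, the robber stays at the centre of a branch set containing no cop. After an announcement, this branch set or an adjacent one contains no announced position. He reaches its centre in at most $2r+1$ steps inside these two sets, neither of which contains a stationary cop.

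Hence $\mathrm{copwidth}_{2r+1}\ge\delta+1$, and so $\mathrm{copwidth}_{2r+1}\ge\max(\nabla_r,\omega_r)$. Theorem 3 gives the stated inequality, which is trivial for edgeless graphs. The equivalences follow from this lower bound, Theorem 3, and the inequality $\mathrm{copwidth}_r\le\mathrm{scol}_{4r}$ of [H]. ∎

**The exponent 2 is optimal.** We show that no bound $\mathrm{scol}_r\le f(r)\,\nabla_{g(r)}^{\gamma}$ holds with $\gamma<2$.

Fix $d$, and let $G$ have vertex set $[t]^d$, with two vertices adjacent when they differ in exactly one coordinate. Then $n=t^d$. For every $s$ we have $\nabla_s\le\sqrt{|E(G)|}=O_d(t^{(d+1)/2})$.

Route each ordered pair of vertices by correcting coordinates from left to right. Each vertex lies on at most $(d+1)n$ routes. Given any order, let $S$ consist of its first $\lfloor n/(2d+2)\rfloor$ vertices. At least half of the routes avoid $S$. So some $v$ has routes avoiding $S$ to a set $W$ of at least $n/2$ vertices.

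Let $T$ be the set of vertices at which the routes from $W$ to $S$ first meet $S$. There are $|W||S|$ such routes, so $|T|\ge|S|/(2d+2)$. For each vertex of $T$, fix a path to it from $v$ of length at most $2d$ with no other vertex in $S$. As in [H], the earliest vertex outside $S$ on these paths strongly $4d$-reaches all of $T$.

Thus $\mathrm{scol}_{4d}(G)=\Omega_d(t^d)$. Letting $t\to\infty$ forces $\gamma\ge2d/(d+1)$, and $d$ is arbitrary.
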